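\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\LL}{\mathbb L}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Balanced metrics on symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact prequantized symplectic manifold of dimension at least four has, for each large $p$, a smooth almost K\"ahler metric for which the Bergman kernel of the renormalized Bochner Laplacian on $L^p$ is exactly constant on the diagonal. Every almost K\"ahler metric is a uniform limit of such balanced metrics. It is a smooth limit of them if and only if its Hermitian scalar curvature is constant. No assumption of stability or on symmetries is needed.
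\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

In \cite[Theorem 2.1]{MM06}, Ma and Marinescu computed the second coefficient in the expansion, due to Dai, Liu and Ma \cite{DLM}, of the Bergman kernel of the spin$^c$ Dirac operator. Its trace is a multiple of the Hermitian scalar curvature, which is the moment map found by Donaldson \cite{D97} on the space of compatible almost complex structures. The same function appears in their expansion \cite{MM08} for the renormalized Bochner Laplacian of Guillemin and Uribe \cite{GU}.

In K\"ahler geometry this identity is the starting point of Donaldson's theorem \cite{D01}. A polarized metric of constant scalar curvature with discrete automorphism group is a limit of \emph{balanced} metrics, that is, of metrics whose Bergman kernel is constant on the diagonal. This constancy is also the condition behind Berezin's quantization \cite{CGR,ALZ}. It is obstructed by Chow stability, and the hypothesis on automorphisms cannot be dropped \cite{OSY}.

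We ask what becomes of this theory on a symplectic manifold. The answer, Theorem \ref{main}, holds for the Guillemin--Uribe quantization in every dimension $2n\ge4$. Balanced metrics always exist at all large levels. Their uniform limits are all the compatible metrics, and their smooth limits are exactly those of constant Hermitian scalar curvature. In particular, the symplectic form of a K-unstable polarized manifold has balanced metrics once integrability is given up. The Hermitian scalar curvature has been studied by Lejmi \cite{Le}, and through the Bergman kernel by Keller and Lejmi \cite{KL}. We know of no earlier general existence theorem for balanced metrics in the non-integrable case.

As in \cite{D01}, we first solve the equation to infinite order in $1/p$. Donaldson then corrects the solution in a finite dimensional space of projective embeddings. That reduction is not available here, because the quantum space moves with the metric. Instead we invert the linearization of the Bergman kernel on functions of all frequencies, and we find a form of the equation that loses no derivatives. Comparing the Berezin transform with the heat operator is an idea of Liu and Ma \cite{LM}; see Fine \cite{Fi} for related K\"ahler estimates. The remaining hypotheses are removed by rapidly oscillating perturbations, in the spirit of Nash \cite{Na}.

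The result has two limitations. The metric depends on $p$, so we do not obtain a regular quantization in the sense of \cite{CGR}. Also, for the kernel of the Dirac operator itself we obtain constancy only up to $O(p^{-\infty})$; see Remark \ref{dirac}.

Section \ref{s1} constructs balanced metrics near a metric that has constant Hermitian scalar curvature and no symmetries. Section \ref{s2} states and proves the main theorem.

\section{Bergman kernel of the renormalized Bochner Laplacian}\label{s1}

Section \ref{s11} fixes notation and recalls the moment map formula. Section \ref{s12} collects the consequences of the spectral gap. We linearize the Bergman kernel in Section \ref{s13}, and solve the nonlinear equation in Section \ref{s14}.

\subsection{Compatible metrics}\label{s11}

Let $(X,\omega)$ be a compact connected symplectic manifold of dimension $2n$. Let $L$ be a Hermitian line bundle on $X$ with a unitary connection of curvature $-2\pi i\omega$. A metric $g$ is \emph{compatible} if $g=\omega(\cdot,J\cdot)$ for an almost complex structure $J$. All compatible metrics have the volume form $dv=\omega^n/n!$, which we omit from integrals. Their Levi-Civita connections satisfy $\sum_a(\nabla_{e_a}J)e_a=0$ for an orthonormal frame $(e_a)$. We write $\Delta=-\Div\grad$, and $H^m_0$ for the real functions of Sobolev class $H^m$ and mean zero. The notation $O(p^{-\infty})$ refers to every $C^l$ norm.

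Let $\cT$ be the bundle of symmetric $2$-tensors $u$ with $u(J\cdot,J\cdot)=-u$. We also view them as endomorphisms. For a section $u$ of $\cT$, the metric $ge^u=g(e^u\cdot,\cdot)$ is compatible. Put
\[
u'=u(J\cdot,\cdot),\qquad \Sigma(u,v)=\langle u,v'\rangle .
\]
Then $u\mapsto u'$ is an orthogonal complex structure on $\cT$, and $\Sigma$ is skew.

For a function $h$ let $Z=\grad h$. The Hamiltonian field $K_h=JZ$ does not depend on $g$, and we set $\{h,f\}=K_hf$. Define the section $\gamma_h=(\cL_{K_h}g)'$ of $\cT$. Up to tensorial terms linear in $dh$,
\begin{equation}\label{gamma}
\gamma_h\equiv\nabla^2h-\nabla^2h(J\cdot,J\cdot),\qquad\text{that is,}\qquad
\gamma_hU\equiv\nabla_UZ+\nabla_{JU}(JZ).
\end{equation}

The \emph{Hermitian scalar curvature} is $S(g)=r^X+\frac14|\nabla J|^2$, where $r^X$ is the scalar curvature. Donaldson's moment map formula \cite{D97} (see also \cite[Chap.~9]{Ga}, \cite{Le}) gives its derivative $\dot S(u)$ in the direction $\dot g=u$:
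\begin{equation}\label{moment}
\int_X h\,\dot S(u)=\frac12\int_X\langle u,\gamma_h\rangle=\frac12\int_X\Sigma(u,\cL_{K_h}g).
\end{equation}
Hence $\int_XS(g)$ does not depend on $g$, and the principal part of $\dot S(u)$ is $\Div\Div u$. The operator $\LL h=\dot S(\gamma_h)$ is self-adjoint with principal symbol $|\xi|^4$, and $\langle\LL h,h\rangle=\frac12\|\cL_{K_h}g\|^2$.

We call $g$ \emph{asymmetric} if it has no nonzero Hamiltonian Killing field. Equivalently, $\LL:H^{m+4}_0\to H^m_0$ is invertible. By \eqref{moment}, this is also equivalent to $\dot S$ being onto $H^m_0$.

We shall use the following form of the contraction principle.

\begin{lem}\label{ift}
Let $M\ge1$, and let $F$ be a $C^2$ map between Banach spaces, defined on the ball of radius $M^{-1}$. Assume $\|F'(0)^{-1}\|\le M$, $\|F''\|\le M$ and $\|F(0)\|\le\frac14M^{-3}$. Then $F$ has a unique zero $h$ with $\|h\|\le\frac12M^{-2}$. Moreover $\|h\|\le2M\|F(0)\|$ and $F'(h)$ is invertible.
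\end{lem}

\begin{proof}
The map $h\mapsto h-F'(0)^{-1}F(h)$ sends this smaller ball to itself, and its derivative there has norm at most $\frac12$.
\end{proof}

\subsection{Spectral gap and localization}\label{s12}

Put $\kappa=2\pi p$. The renormalized Bochner Laplacian on sections of $L^p$ is
\[
\Delta_p=\nabla^*\nabla-n\kappa .
\]
Let $\cH_p$ be the span of its eigensections with eigenvalue less than $\kappa$, and let $P_p$ be the orthogonal projection onto $\cH_p$. The \emph{Bergman function} is $B_p(g)(x)=P_p(x,x)$. Let $d_p=\int_X\mathrm{Td}(X)e^{p\omega}$. We call $g$ \emph{balanced at level $p$} if
\[
B_p(g)\equiv d_p/\Vol(X).
\]
For a K\"ahler metric and large $p$ one has $\cH_p=H^0(X,L^p)$, and this is the usual notion.

We quote two results. Both hold uniformly when $g$ ranges over a set of compatible metrics that is bounded in $C^\infty$.

First, by \cite{GU} and \cite[Corollary 1.2]{MM02}, for large $p$,
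\begin{equation}\label{gap}
\operatorname{Spec}\Delta_p\subset[-C,C]\cup[2\kappa-C,\infty),\qquad\dim\cH_p=d_p .
\end{equation}

Second, by \cite[Theorems 0.1, 0.2]{MM08}, there are local invariants $b_r(g)$, polynomial in the curvature, $J$ and their derivatives, such that for every $k$,
\begin{equation}\label{exp}
B_p(g)=\sum_{r=0}^kb_r(g)\,p^{n-r}+O(p^{n-k-1}),\qquad b_0=1,\quad b_1=\frac{S(g)}{8\pi}.
\end{equation}
This holds in every $C^l$ norm, and also after differentiation with respect to parameters on which $g$ depends smoothly.

For a section $s$ of $L^p$, define the $1$-form $Ts$ by $Ts(U)=\nabla_{JU}s-i\nabla_Us$. We have
\begin{equation}\label{curv}
\nabla^2s(U,V)-\nabla^2s(V,U)=-i\kappa\,\omega(U,V)s,\qquad
\nabla^*(\nabla_{J\cdot}\,s)=in\kappa s .
\end{equation}
The second identity follows from the first and from $\sum_a(\nabla_{e_a}J)e_a=0$. It implies $\Delta_p=\frac12T^*T$.

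For the rest of this subsection and in Section \ref{s13}, let $g_p$ be a sequence of compatible metrics converging in $C^\infty$. All objects at level $p$ refer to $g_p$. For sections, functions and tensors put
\[
\|u\|_k^2=\sum_{l\le k}p^{-l}\|\nabla^lu\|_{L^2}^2 .
\]
Let $\|u\|_{k,x}$ be the same norm with each $\nabla^lu$ multiplied by $e^{-c\sqrt p\,d(x,\cdot)}$, where $c>0$ is small and fixed. Let $(s_j)$ be an orthonormal basis of $\cH_p$ with $\Delta_ps_j=\lambda_js_j$, and put $R_j=(\Delta_p-\lambda_j)^{-1}(1-P_p)$.

\begin{lem}\label{local}
For all $k,l$, uniformly in $j$ and on $X$,
\begin{gather}
\|R_ju\|_{k+2}\le Cp^{-1}\|u\|_k,\qquad\|R_ju\|_{k+2,x}\le Cp^{-1}\|u\|_{k,x},\label{res}\\
\sum_j|\nabla^ls_j|^2\le Cp^{n+l},\qquad\sum_j|\nabla^lTs_j|^2=o(p^{n+l+1}).\label{sums}
\end{gather}
The Berezin transform $\mathcal B_pf(x)=p^{-n}\int_X|P_p(x,y)|^2f(y)\,dv(y)$ satisfies
\begin{equation}\label{heat}
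\|(\mathcal B_p-e^{-\Delta/2\kappa})f\|_k\le o(1)\|f\|_0 .
\end{equation}
\end{lem}

\begin{proof}
For $|\lambda|=\kappa$, \eqref{gap} gives $\|(\Delta_p-\lambda)^{-1}u\|_1\le Cp^{-1}\|u\|_{-1}$, where $\|\cdot\|_{-1}$ is dual to $\|\cdot\|_1$. Conjugation by $e^w$, with $|dw|\le c\sqrt p$, changes $\Delta_p$ by an operator of norm $O(cp)$ between these spaces. The bound therefore persists with the weight $e^w$ if $c$ is small.

On balls of radius $p^{-1/2}$, in a radial gauge and after dilation by $\sqrt p$, the operators $p^{-1}\Delta_p$ are uniformly elliptic with coefficients bounded in $C^\infty$. So the resolvent gains two derivatives in all the weighted norms. Now, for any $N\ge1$,
\[
R_j=\frac1{2\pi i}\oint_{|\lambda|=\kappa}\frac{(\Delta_p-\lambda)^{-1}}{\lambda-\lambda_j}\,d\lambda,\qquad
P_p=\frac1{2\pi i}\oint_{|\lambda|=\kappa}\lambda^{N-1}(\lambda-\Delta_p)^{-N}d\lambda .
\]
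The first formula gives \eqref{res}. The second, with the Sobolev embedding, gives
\begin{equation}\label{decay}
|\nabla_x^l\nabla_y^{l'}P_p(x,y)|\le Cp^{n+(l+l')/2}e^{-c\sqrt p\,d(x,y)} .
\end{equation}
This contains the first bound in \eqref{sums}.

Around any convergent sequence of centres, the dilated operators converge locally to the Landau operator on $\mathbb R^{2n}$, whose spectrum is $4\pi\mathbb N$. Apply their resolvents to a compactly supported section. The results are bounded in $L^2$, so they converge locally to the unique $L^2$ solution of the limit equation. Hence the dilated kernels $p^{-n}P_p$ converge to the kernel of the projection onto the null space of the Landau operator. By \eqref{decay} they converge in $C^\infty_{\rm loc}$.

The limit kernel is annihilated by the limit of $T$, which proves the second bound in \eqref{sums}. Its squared modulus is $e^{-\pi|z-z'|^2}$. This is also the limit of the dilated kernel of $e^{-\Delta/2\kappa}$, which obeys bounds of the form \eqref{decay}. Schur's test gives \eqref{heat}.
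\end{proof}

By \eqref{sums} and the pointwise Cauchy--Schwarz inequality, any sections $u_j$ of $L^p$ satisfy
\begin{equation}\label{CS}
\Big\|\sum_j\langle u_j,s_j\rangle\Big\|_k\le Cp^{n/2}\Big(\sum_j\|u_j\|_k^2\Big)^{1/2},
\end{equation}
where the bracket is the pointwise product. The same holds for $\|\cdot\|_{k,x}$.

\subsection{Variation of the Bergman kernel}\label{s13}

A variation $\dot g=u$ changes $\Delta_p$ by $-\nabla^*u\nabla$ and does not change the $L^2$ product. First order perturbation theory gives
\begin{equation}\label{dotB}
\dot B_p(u)=2\re\sum_j\big\langle R_j\nabla^*(u\nabla s_j),s_j\big\rangle .
\end{equation}
We study the operator on functions
\[
\cA_ph=\frac1{2\kappa p^n}\Big(\dot B_p(\gamma_h)-\langle dh,dB_p\rangle\Big).
\]
Put $\varphi(t)=1-(1+t)e^{-t}$. This function is positive for $t>0$, is asymptotic to $t^2/2$ at $0$, and tends to $1$ at infinity. The first estimate will be used at frequencies comparable to $\sqrt p$ or larger.

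\begin{prop}\label{high}
For $k\ge2$ we have $\|\cA_ph-\varphi(\Delta/2\kappa)h\|_k\le o(1)\|h\|_k$.
\end{prop}

\begin{proof}
Let $s$ be a section of $L^p$. In this proof, $\equiv$ denotes equality modulo contractions, with coefficients bounded in $C^\infty$, of
\begin{equation}\label{errors}
dh\otimes\nabla Ts,\qquad dh\otimes\nabla s,\qquad\kappa h\,Ts .
\end{equation}
Differentiating $Ts$ shows that $\nabla^2s(U,JV)-i\nabla^2s(U,V)$ is linear in $\nabla Ts$ and $\nabla s$. We use this twice, together with \eqref{curv}:
\begin{align*}
\nabla^2s(JU,JZ)&\equiv i\nabla^2s(JU,Z)\equiv-\nabla^2s(Z,U)-\kappa\,dh(U)s\\
&=-\nabla^2s(U,Z)-\kappa\big(dh(U)+i\,dh(JU)\big)s .
\end{align*}
Also $(dh(U)+i\,dh(JU))s=\nabla_U(hs)+i\nabla_{JU}(hs)-ih\,Ts(U)$. Put $v=\nabla_Zs+\kappa hs$. By \eqref{gamma},
\begin{align*}
\nabla_{\gamma_hU}s&\equiv\nabla_U(\nabla_Zs)+\nabla_{JU}(\nabla_{JZ}s)-\nabla^2s(U,Z)-\nabla^2s(JU,JZ)\\
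&\equiv\nabla_Uv+\nabla_{JU}\big(iv+Ts(Z)\big).
\end{align*}
Applying $\nabla^*$ and \eqref{curv}, we find
\begin{equation}\label{comm}
\nabla^*(\gamma_h\nabla s)=\Delta_pv+in\kappa\,Ts(Z)+\nabla^*E(s),
\end{equation}
where $E(s)$ is a sum of terms \eqref{errors}.

Take $s=s_j$ and write $v_j$ for $v$. Since $R_j\Delta_pv_j=(1-P_p)v_j+\lambda_jR_jv_j$, we get
\[
R_j\nabla^*(\gamma_h\nabla s_j)=(1-P_p)v_j+R_je_j,\qquad
e_j=\lambda_jv_j+in\kappa\,Ts_j(Z)+\nabla^*E(s_j).
\]
By \eqref{gap}, \eqref{sums} and $\|dh\|_{k-1}\le C\sqrt p\,\|h\|_k$,
\[
\Big(\sum_j\|e_j\|_{k-2}^2\Big)^{1/2}=o(p^{n/2+2})\|h\|_k .
\]
By \eqref{res} and \eqref{CS}, the terms $R_je_j$ contribute $o(p^{n+1})\|h\|_k$ to \eqref{dotB}.

The main terms are explicit. First,
\[
2\re\sum_j\langle v_j,s_j\rangle=\langle dh,dB_p\rangle+2\kappa hB_p .
\]
Next, the sum of $\nabla_Z+\kappa h$ and its adjoint is multiplication by $f=(\Delta+2\kappa)h$. Hence $2\re\sum_j\langle P_pv_j,s_j\rangle$ is the diagonal of the kernel of $P_pfP_p$, which is $p^n\mathcal B_pf$. Thus, up to an error $o(1)\|h\|_k$,
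\[
\cA_ph=p^{-n}B_p\,h-\mathcal B_p(1+\Delta/2\kappa)h .
\]
We conclude by \eqref{exp} and \eqref{heat}.
\end{proof}

At low frequencies $\varphi$ is too small for this estimate to help. There the coefficient $b_1$ takes over.

\begin{prop}\label{low}
Suppose $dB_p(g_p)=O(p^{-\infty})$. For each $k$ there is $k'$ such that
\[
\Big\|\cA_ph-\frac{\LL h}{8\kappa^2}\Big\|_k\le Cp^{-5/2}\sum_{l\le5}\|\nabla^lh\|_{k'} .
\]
\end{prop}

\begin{proof}
Put $E_p=p^{-n}\dot B_p-(8\pi p)^{-1}\dot S$. It suffices to prove
\begin{equation}\label{Ep}
\|E_pu\|_k\le Cp^{-3/2}\sum_{l\le3}\|\nabla^lu\|_{k'},
\end{equation}
and then to take $u=\gamma_h$.

We have two bounds on $E_p$. By \eqref{dotB}, \eqref{res}, \eqref{sums}, \eqref{CS} and the Sobolev embedding on a ball of radius $p^{-1/2}$, with $k'=k+n+3$,
\begin{equation}\label{Ep1}
p^{-l/2}|\nabla^lE_pu|(x)\le Cp^{n/2}\|u\|_{k',x}\qquad(l\le k).
\end{equation}
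By \eqref{exp} with a parameter, $E_pu=O(p^{-2})$ in $C^k$ when $u$ stays in a bounded subset of $C^\infty$.

By a partition of unity, assume that $u$ is supported in a small coordinate ball on which $\cT$ is trivialized. For $x$ in a slightly larger ball, let $u_x$ be the Taylor polynomial of degree two of $u$ at $x$, multiplied by a fixed cutoff equal to $1$ near that larger ball. For other $x$ put $u_x=0$. Apply the second bound to $u_x$, and \eqref{Ep1} to $u-u_x$:
\[
p^{-l/2}|\nabla^lE_pu|(x)\le Cp^{-2}\sum_{a\le2}|\nabla^au|(x)+Cp^{n/2}\|u-u_x\|_{k',x}.
\]

We now square and integrate in $x$. For $l\le2$, Taylor's formula bounds $\partial^l(u-u_x)(x+z)$ by $C|z|^{3-l}\int_0^1|\partial^3u|(x+tz)\,dt$. For $l\ge3$ the derivative of the polynomial vanishes. The cutoff and the points outside the chart give exponentially small terms. Since $p^n\int e^{-2c\sqrt p|z|}|z|^{2a}dz=O(p^{-a})$, we obtain
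\[
p^n\int_X\|u-u_x\|_{k',x}^2\,dv(x)\le Cp^{-3}\sum_{l\le3}\|\nabla^lu\|_{k'}^2 .
\]
This proves \eqref{Ep}.
\end{proof}

Let $\Pi$ be the orthogonal projection onto functions of mean zero.

\begin{thm}\label{inverse}
Suppose that $\lim g_p$ is asymmetric and $dB_p(g_p)=O(p^{-\infty})$. For $k\ge2$ and large $p$, the operator $\Pi\cA_p$ is invertible on $H^k_0$. Its inverse has norm $O(p^2)$ with respect to $\|\cdot\|_k$.
\end{thm}

\begin{proof}
Fix $0<\delta<1$. Write $y\in H^k_0$ as $y_1+y_2$, where $y_1$ is the component in the eigenspaces of $\Delta$ with eigenvalue at most $2\kappa\delta^2$. Put
\[
Qy=8\kappa^2\LL^{-1}y_1+\varphi(\Delta/2\kappa)^{-1}y_2 .
\]
The norm $\|\cdot\|_k$ is uniformly equivalent to $\|(1+\Delta/p)^{k/2}\cdot\|_{L^2}$. The operators $\LL^{-1}:H^a_0\to H^{a+4}_0$ are uniformly bounded, because the limit metric is asymmetric. Hence
\[
\sum_{l\le5}\|\nabla^l\LL^{-1}y_1\|_{k'}\le C(1+\delta\sqrt p)\|y\|_k,\qquad
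\|\varphi(\Delta/2\kappa)^{-1}y_2\|_k\le C\delta^{-4}\|y\|_k .
\]
Propositions \ref{low} and \ref{high}, applied to the two terms of $Qy$, give
\[
\|\Pi\cA_pQy-y\|_k\le C\big(\delta+p^{-1/2}+o(1)\delta^{-4}\big)\|y\|_k .
\]
Choose $\delta$ small and then $p$ large. A Neumann series gives a right inverse of norm $O(p^2)$.

Finally, $1-\varphi(\Delta/2\kappa)$ is compact. By Proposition \ref{high}, $\Pi\cA_p$ is an invertible operator plus a compact one. It has index zero, so it is invertible.
\end{proof}

\subsection{Solving the equation}\label{s14}

\begin{thm}\label{quant}
Let $g$ be asymmetric, with $S(g)$ constant. For all large $p$ there is a smooth compatible metric $\hat g_p$ that is balanced at level $p$, and $\hat g_p-g=O(1/p)$ in every $C^l$ norm.
\end{thm}

\begin{proof}
\emph{Step 1: a solution to infinite order.} Consider $g(\tau)=g\exp\gamma_{h(\tau)}$ with $h(\tau)\sim\sum_{r\ge1}h_r\tau^r$. In the formal series $\sum_{r\ge1}\tau^{r-1}b_r(g(\tau))$, the term of order zero is the constant $S(g)/8\pi$. The coefficient of $\tau^r$ is $\LL h_r/8\pi$ plus a function determined by $h_1,\dots,h_{r-1}$. We choose the $h_r$ successively so that each coefficient is constant. By Borel's lemma and \eqref{exp}, we get metrics $g_p=g(1/p)$ with $dB_p(g_p)=O(p^{-\infty})$.

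\emph{Step 2: an equation without loss of derivatives.} Fix $m>n+1$. From now on $\gamma_h$ refers to $g_p$. For small $h\in H^{m+2}_0$ put
\[
g_h=g_pe^{\gamma_h},\qquad F_p(h)=\Delta_{g_h}B_p(g_h).
\]
We claim that $F_p$ is a smooth map into $H^m_0$ on a ball of radius $p^{-N}$, and that $\|F_p''\|\le p^N$ there, for some $N=N(m)$.

Let $G$ be a complex symmetric tensor of class $H^m$, within $p^{-N_1}$ of the inverse metric $g_p^{-1}$. Let $H_G=\nabla^*G\nabla$, the adjoint being taken with respect to $dv$. It maps $H^{m+1}$ to $H^{m-1}$ and is affine in $G$.

If $N_1$ is large, a Neumann series shows that $(\lambda+n\kappa-H_G)^{-1}$ exists for $|\lambda|=\kappa$. It is holomorphic in $G$, and its norm from $H^{m-1}$ to $H^{m+1}$ is bounded by a power of $p$. Let $P_G$ be the corresponding Riesz projection and $\sigma_j=P_Gs_j$. The contour integrals show that both $\sigma_j$ and $H_G\sigma_j$ are holomorphic in $G$ with values in $H^{m+1}$, with polynomial bounds.

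For real $G$, the projection $P_G$ is orthogonal of rank $d_p$. Increasing $N_1$, we may assume that the Gram matrix of the $\sigma_j$ is within $\frac12$ of the identity. The diagonal of $P_G$ is then $\sum M^{jk}\langle\sigma_j,\sigma_k\rangle$, where $(M^{jk})$ is formed from the inverse Gram matrix. Moreover
\[
\Delta_G\langle\sigma_j,\sigma_k\rangle=\langle H_G\sigma_j,\sigma_k\rangle+\langle\sigma_j,H_G\sigma_k\rangle-2G(\nabla\sigma_j,\nabla\sigma_k).
\]
The right side lies in the algebra $H^m$. All these expressions extend holomorphically to complex $G$ when $\overline{\sigma_k(G)}$ is replaced by $\overline{\sigma_k(\overline G)}$, and they remain polynomially bounded. Cauchy's estimates prove the claim.

\emph{Step 3: the exact solution.} We have
\begin{align*}
F_p'(0)h&=\Delta\dot B_p(\gamma_h)+\Div(\gamma_h\grad B_p)\\
&=2\kappa p^n\Delta\Pi\cA_ph+\big[\Delta\langle dh,dB_p\rangle+\Div(\gamma_h\grad B_p)\big].
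\end{align*}
By \eqref{gamma}, $\Div\gamma_h=-d\Delta h$ modulo terms of order two in $h$. So the third derivatives of $h$ cancel in the bracket. The bracket is therefore a second order operator, with coefficients $O(p^{-\infty})$.

By Theorem \ref{inverse} with $k=m+2$, the map $F_p'(0):H^{m+2}_0\to H^m_0$ has a polynomially bounded inverse. Since $F_p(0)=O(p^{-\infty})$, Lemma \ref{ift} gives a zero $h_p$ for large $p$. Its $H^{m+2}$ norm is smaller than every power of $1/p$, and $F_p'(h_p)$ is invertible. The function $B_p(g_{h_p})$ is harmonic, hence constant, and its integral is $d_p$.

\emph{Step 4: regularity.} We use Angenent's parameter trick \cite{An}, with $p$ fixed. A Hamiltonian flow $\Phi_t$, with generator $V$, lifts to automorphisms of $L$ preserving the metric and connection. So $\Phi_t^*h_p$ is a zero of the map $F_p^t$ built from $\Phi_t^*g_p$ in place of $g_p$. By Step 2, $F_p^t(h)$ is jointly smooth in $(t,h)$.

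The curve $t\mapsto\Phi_t^*h_p$ is continuous in $H^{m+2}$, so it is smooth by the implicit function theorem. Thus $V^lh_p\in L^2$ for all $l$. Take finitely many Hamiltonian fields $V_i$ that span $TX$. The operators $\sum_iV_i^{2l}$ are elliptic, so $h_p$ is smooth.

Finally, apply Step 3 with any larger $m$. By the uniqueness in Lemma \ref{ift}, it gives the same $h_p$ once $p$ is large. Hence $h_p=O(p^{-\infty})$ in every $C^l$ norm, and we take $\hat g_p=g_{h_p}$.
\end{proof}

\begin{rem}\label{dirac}
By \cite[Theorems 1.4, 2.1]{MM06}, the pointwise trace of the Bergman kernel of the spin$^c$ Dirac operator also has a uniform expansion of the form \eqref{exp}, with the same $b_0$ and $b_1$. Under the hypotheses of Theorem \ref{quant}, Step 1 therefore makes this trace constant up to $O(p^{-\infty})$. We have not extended Steps 2 and 3 to that operator, whose zeroth order part contains second derivatives of the metric.
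\end{rem}

\section{Existence of balanced metrics}\label{s2}

The main theorem is stated in Section \ref{s21}. In Section \ref{s22} we remove the symmetries of a metric without changing $S$. In Section \ref{s23} we change $S$ while moving the metric little in $C^0$. Section \ref{s24} completes the proof. We assume $n\ge2$ throughout.

\subsection{Main result}\label{s21}

\begin{thm}\label{main}
Let $(X,\omega)$ be a compact connected symplectic manifold of dimension $2n\ge4$, with a prequantum line bundle $L$. Let $g$ be any compatible metric.
\begin{enumerate}
\item For all large $p$ there are smooth compatible metrics $g_p$, balanced at level $p$, such that $g_p\to g$ in $C^0$.
\item They can be chosen to converge to $g$ in $C^\infty$ if and only if $S(g)$ is constant.
\item Every $C^0$ neighbourhood of $g$ contains the limit of a sequence of balanced metrics that converges in $C^\infty$.
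\end{enumerate}
\end{thm}

For a balanced metric, the orthogonal projections $\pi_x$ onto the coherent states $P_p(\cdot,x)$ resolve the identity with respect to the Liouville measure, and the trace formula for Toeplitz operators is exact:
\[
\frac{d_p}{\Vol(X)}\int_X\pi_x\,dv(x)=\mathrm{Id}_{\cH_p},\qquad
\operatorname{Tr}(P_pfP_p)=\frac{d_p}{\Vol(X)}\int_Xf\,dv .
\]
In particular, the Kodaira map of $\cH_p$ has its centre of mass for $dv$ at the origin.

\subsection{Waves and the removal of symmetries}\label{s22}

Let $\phi\in C^\infty(X)$, and suppose that $\xi=d\phi$ does not vanish on a coordinate ball $U$. Let $a\in C_c^\infty(U)$. We identify vectors and covectors by $g$. Since $n\ge2$, there is a unit vector field $e$ on $U$ orthogonal to $\xi$ and $J\xi$. Put
\begin{equation}\label{wave}
A=\frac{e\otimes e-Je\otimes Je}{\sqrt2},\qquad
w(x,\theta)=a\,(A\cos\theta+A'\sin\theta).
\end{equation}
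Then $w$ is a section of $\cT$ for each $\theta\in S^1$, and
\begin{equation}\label{wprop}
w(\xi,\cdot)=w(J\xi,\cdot)=0,\qquad\partial_\theta w=w',\qquad\Sigma(w,\partial_\theta w)=-a^2 .
\end{equation}
For any function $u(x,\theta)$, write $[u](x)=u(x,\phi(x)/\ep^2)$, and let $\overline u$ be its average over $\theta$.

\begin{lem}\label{osc}
For every function $\psi$ and vector field $K$,
\[
\Big|\int_X\psi\,\langle[w'],\cL_Kg\rangle\Big|\le C\ep^2\|\psi\|_{H^1}\|K\|_{H^1}.
\]
\end{lem}

\begin{proof}
The integral is the real part of $\int\psi\,e^{i\phi/\ep^2}\mathbf A^{ab}\nabla_aK_b$, for a smooth compactly supported complex tensor $\mathbf A$ with $\mathbf A^{ab}\xi_a=0$. Let $V=\xi/|\xi|^2$. Write $e^{i\phi/\ep^2}=-i\ep^2V(e^{i\phi/\ep^2})$ and integrate by parts. The only term with two derivatives of $K$ is $\ep^2\psi\,e^{i\phi/\ep^2}\mathbf A^{ab}\nabla_a\nabla_VK_b$, up to a constant and lower order terms. Integrate it by parts in the index $a$. The derivative of the exponential drops out because $\mathbf A^{ab}\xi_a=0$.
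\end{proof}

The next proof uses the quadratic approximation of a moment map at a symmetric point, as in \cite{AMM}.

\begin{prop}\label{break}
Every compatible metric $g$ is a $C^\infty$ limit of asymmetric compatible metrics $g_t$ with $S(g_t)=S(g)$.
\end{prop}

\begin{proof}
Let $\mathfrak k$ be the space of mean zero functions in $\ker\LL$, and suppose $r=\dim\mathfrak k>0$. We identify $\mathfrak k$ with its dual by the $L^2$ product.

Let $v$ range over a finite dimensional space $W$ of smooth sections of $\cT$ with $\dot S(v)=0$. For small $v$, the implicit function theorem gives $h(v)=O(|v|^2)$, orthogonal to $\ker\LL$, such that
\[
\nu(v):=S\big(g\exp(v+\gamma_{h(v)})\big)-S(g)\in\mathfrak k .
\]
This works in every Sobolev space of high order, and $h(v)$ is smooth by elliptic regularity. For $k\in\mathfrak k$ we have $\cL_{K_k}g=0$. Integrating \eqref{moment} along the path $g\exp\tau(v+\gamma_{h(v)})$, $0\le\tau\le1$, gives
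\[
\nu(v)=q(v)+O(|v|^3),\qquad\langle q(v),k\rangle=\frac14\int_X\Sigma(v,\cL_{K_k}v).
\]

Suppose that $q:W\to\mathfrak k$ has a zero $v_0$ at which $dq$ is onto. Since $t^{-2}\nu(tv)\to q(v)$ in $C^1$, for small $t$ there are $v_t\to v_0$ such that $\nu(tv_t)=0$ and $d\nu$ is onto at $tv_t$. The resulting metrics $g_t$ converge smoothly to $g$, and $S(g_t)=S(g)$. At $g_t$, variations of $h$ give all of $H^m_0/\mathfrak k$ and variations of $v$ give $\mathfrak k$. So $\dot S$ is onto, and $g_t$ is asymmetric.

It remains to construct $W$. Choose inductively distinct points $x_1,\dots,x_r$ and covectors $\xi_i$ at $x_i$, such that the functionals $e_i(k)=\xi_i(K_k(x_i))$ form a basis of $\mathfrak k$. Choose $2r$ waves \eqref{wave} with disjoint supports, two near each $x_i$, with $d\phi$ close to $\xi_i$ and to $-\xi_i$ respectively, and with $\int a^2=1$. The functionals
\[
\ell_i(k)=\int_Xa_i^2\,K_k(\phi_i),\qquad1\le i\le2r,
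\]
can thus be made arbitrarily close to $e_1,\dots,e_r,-e_1,\dots,-e_r$.

Put $v_i=\ep[w_i]-\gamma_{f_i}$, where $f_i\perp\ker\LL$ solves $\LL f_i=\dot S(\ep[w_i])$. This is solvable by \eqref{moment}, and $\dot S(v_i)=0$. Lemma \ref{osc} with $\psi=1$ gives
\[
\|\gamma_{f_i}\|_{L^2}^2=\ep\int_X\langle[w_i],\gamma_{f_i}\rangle\le C\ep^3\|f_i\|_{H^2}.
\]
Hence $\|\gamma_{f_i}\|_{L^2}=O(\ep^3)$. Also $\ep[w_i]$ and $\gamma_{f_i}$ are $O(\ep^{-1})$ in $H^1$. The bilinear form $\int\Sigma(\cdot,\cL_{K_k}\cdot)$ is symmetric, so the corrections $\gamma_{f_i}$ contribute $O(\ep^2)$ to $q$. By \eqref{wprop},
\[
q\Big(\sum_it_iv_i\Big)\longrightarrow-\frac14\sum_{i=1}^{2r}t_i^2\ell_i\qquad(\ep\to0).
\]
The map $\sum_{i\le r}(t_i^2-t_{i+r}^2)e_i$ has a zero at $(1,\dots,1)$ with surjective differential. Such a zero persists under small perturbations, so the span of the $v_i$ serves as $W$.
\end{proof}

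\subsection{Oscillating metrics}\label{s23}

\begin{prop}\label{step}
Let $g$ be asymmetric, and let $a,\phi$ be as in \eqref{wave}. Every $C^0$ neighbourhood of $g$ contains a smooth asymmetric compatible metric with Hermitian scalar curvature
\[
f=S(g)-\tfrac14\{\phi,a^2\}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: averaging.} Let $u(x,\theta)$ be a section of $\cT$ depending on $\theta\in S^1$. The expression $S(ge^u)$ is a polynomial of weight at most two in $\nabla u$ and $\nabla^2u$, with coefficients smooth in $(x,u)$. Replacing $\nabla$ by $\nabla+\ep^{-2}\xi\,\partial_\theta$ defines a function $\mathcal S(u)$ on $X\times S^1$ with $S(ge^{[u]})=[\mathcal S(u)]$. Then $\ep^4\mathcal S(u)$ is polynomial in $\ep^2$. Its part of degree zero in $\ep$ vanishes at $u=0$ and has linear term $\partial_\theta^2u(\xi,\xi)$.

Put $g_\tau=ge^{\tau u}$, and let $\Sigma_\tau$ be the form $\Sigma$ of $g_\tau$. For a vector field $K$ we have
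\[
\cL_K[g_\tau]=\big[\cL_Kg_\tau+\ep^{-2}K(\phi)\,\partial_\theta g_\tau\big],
\]
where $\theta$ is held fixed in the first term on the right. Apply \eqref{moment} along $[g_\tau]$, $0\le\tau\le1$, and average over all translates of $u$ in $\theta$. Since $\int\{h,\phi\}\,\mathcal W=\int h\{\phi,\mathcal W\}$ for any function $\mathcal W$, we obtain
\begin{equation}\label{mean}
\overline{\mathcal S(u)}=\overline{S(ge^{u(\cdot,\theta)})}+\frac1{2\ep^2}\{\phi,\mathcal W(u)\},\qquad
\mathcal W(u)=\int_0^1\overline{\Sigma_\tau(\partial_\tau g_\tau,\partial_\theta g_\tau)}\,d\tau .
\end{equation}
At each point, the linear symplectic map $J$ pulls $ge^u$ back to $ge^{-u}$. Therefore $\mathcal W$ is even in $u$, and
\begin{equation}\label{W}
\mathcal W(u)=\tfrac12\,\overline{\Sigma(u,\partial_\theta u)}+O(u^4).
\end{equation}

\emph{Step 2: a solution to infinite order.} Let $A_0=\xi\otimes\xi-J\xi\otimes J\xi$. We solve $\mathcal S(u)=f$ by a formal series $u=\sum_{r\ge1}\ep^ru_r$ with
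\[
u_1=w,\qquad u_r=\gamma_{h_r}+c_rA_0\quad(r\ge2).
\]
Here $h_r$ is independent of $\theta$, while $\overline{c_r}=0$ and $c_r$ vanishes for $x\notin\supp a$.

The tensor $A_0$ is orthogonal to $A$, $A'$ and $A_0'$. So the quadratic term in \eqref{W} is exactly $-\ep^2a^2/2$, whatever the $h_r$ and $c_r$ are. By \eqref{mean}, $\overline{\mathcal S(u)}=f+O(\ep^2)$. Since $w(\xi,\xi)=0$, we also have $\ep^4\mathcal S(u)=O(\ep^2)$.

Let $r\ge2$, and suppose that $u_1,\dots,u_{r-1}$ have been chosen. The coefficient of $\ep^r$ in $\ep^4\mathcal S(u)$ is $|\xi|^4\partial_\theta^2c_r$ plus a known function. That function is independent of $\theta$ outside $\supp a$. We choose $c_r$ so that the sum is independent of $\theta$.

By \eqref{mean} and \eqref{W}, the coefficient of $\ep^r$ in $\overline{\mathcal S(u)}$ is $\LL h_r$ plus a known function. Indeed, the terms of degree at least four in $\mathcal W$ involve, at order $\ep^{r+2}$, only $u_1,\dots,u_{r-1}$. The known function has mean zero, because $\int S$ does not depend on the metric. Since $g$ is asymmetric, we can choose $h_r$ to make this coefficient vanish.

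Sum the series by Borel's lemma and put $g_\ep=ge^{[u]}$. Then
\[
\|g_\ep-g\|_{C^0}=O(\ep),\qquad\|g_\ep\|_{C^l}=O(\ep^{-2l}),\qquad S(g_\ep)=f+O(\ep^\infty).
\]

\emph{Step 3: a uniform Korn inequality.} For a vector field $K$, with norms and derivatives taken for $g$,
\[
\cL_Kg_\ep=\cL_Kg+\ep^{-1}K(\phi)[w']+O(|K|)+O(\ep|\nabla K|).
\]
Take the $L^2$ product with $\cL_Kg$ and apply Lemma \ref{osc} with $\psi=K(\phi)$:
\[
\|\cL_Kg\|_{L^2}^2\le C\big(\|\cL_Kg_\ep\|_{L^2}+\|K\|_{L^2}+\ep\|K\|_{H^1}\big)\|K\|_{H^1}.
\]
Korn's inequality for $g$ now gives $\|K\|_{H^1}\le C(\|\cL_Kg_\ep\|_{L^2}+\|K\|_{L^2})$ for small $\ep$.

For Hamiltonian $K$, the last term can be dropped. Otherwise there would be $\ep_j\to0$ and Hamiltonian fields $K_j$ with $\|K_j\|_{L^2}=1$ and $\|\cL_{K_j}g_{\ep_j}\|_{L^2}\to0$. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a nonzero Hamiltonian field $K$. In Darboux coordinates $K_j$ is divergence free, so
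\[
(\cL_{K_j}g_{\ep_j})_{ab}=\partial_c(K_j^c\,g_{\ep_j,ab})+g_{\ep_j,cb}\,\partial_aK_j^c+g_{\ep_j,ac}\,\partial_bK_j^c .
\]
Since $g_{\ep_j}\to g$ uniformly, this tends to $\cL_Kg$ as a distribution. Thus $\cL_Kg=0$, which contradicts asymmetry.

It follows that the operator $\LL_\ep$ of $g_\ep$ is bounded below on $H^0_0$ by a positive constant independent of $\ep$.

\emph{Step 4: the exact solution.} Fix $m>n+1$. The operators $\LL_\ep$ are uniformly elliptic, with coefficients bounded in $C^\infty$ after dilation of balls of radius $\ep^2$ and multiplication by $\ep^8$. By Step 3 and elliptic estimates, the norm of $\LL_\ep^{-1}:H^m_0\to H^{m+4}_0$ is bounded by a power of $1/\ep$.

Now let $\gamma_h$ refer to $g_\ep$. The map
\[
H^{m+4}_0\to H^m_0,\qquad h\mapsto S(g_\ep e^{\gamma_h})-f,
\]
has a second derivative bounded by a power of $1/\ep$ on a ball whose radius is a power of $\ep$. Its value at $0$ is $O(\ep^\infty)$. Lemma \ref{ift} gives a zero $h$ whose $H^{m+4}$ norm is $O(\ep^\infty)$.

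The equation is elliptic at this solution, so $h$ is smooth. The derivative of the map at $h$ is invertible, so the metric $g_\ep e^{\gamma_h}$ is asymmetric. It tends to $g$ in $C^0$ as $\ep\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s24}

We first prove (3). By Proposition \ref{break}, we may assume that $g$ is asymmetric. Let $\overline S$ be the mean value of $S(g)$, and write $\overline S-S(g)=\Div Y$. Cut $Y$ by a partition of unity subordinate to Darboux balls. This writes $\Div Y$ as a finite sum of terms $\{\phi,\psi\}$, where $\psi$ is compactly supported in one of the balls and $\phi$ is, on that ball, a coordinate up to sign.

Take a cutoff $\chi$ in the ball with $\chi=1$ on $\supp\psi$. Then $\psi=a_+^2-a_-^2$ with $a_\pm=(\psi\pm\chi)/2$. After rescaling the functions $\phi$ by constants, we get
\[
\overline S-S(g)=-\frac14\sum_{i=1}^N\{\phi_i,a_i^2\},
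\]
with each pair $(a_i,\phi_i)$ as in \eqref{wave}. These pairs remain admissible when the metric changes. So $N$ applications of Proposition \ref{step} give an asymmetric metric with Hermitian scalar curvature $\overline S$, arbitrarily close to $g$ in $C^0$. By Theorem \ref{quant}, it is a smooth limit of balanced metrics. This proves (3).

For (1), choose by (3) metrics $g^{(j)}\to g$ in $C^0$, each a smooth limit of metrics $g_p^{(j)}$ balanced at level $p$. Take $p_j$ increasing, with $\|g_p^{(j)}-g^{(j)}\|_{C^j}\le1/j$ for all $p\ge p_j$. Put $g_p=g_p^{(j)}$ for $p_j\le p<p_{j+1}$.

For (2), suppose that $S(g)$ is constant. Proposition \ref{break} gives asymmetric metrics $g^{(j)}\to g$ in $C^\infty$ with $S(g^{(j)})$ constant. Theorem \ref{quant} and the same diagonal argument give balanced metrics converging smoothly to $g$.

Conversely, suppose that balanced metrics $g_p$ converge smoothly to $g$. By the uniformity of \eqref{exp}, $dS(g_p)=O(1/p)$. Hence $S(g)$ is constant. \qed

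\end{document}
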